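# Pull to a Few Roots, Then Push: Exact Counting and Averaging in Dynamic Networks in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $n$ nodes whose communication graph is connected in every round but otherwise changes arbitrarily. With $O(\log n)$-bit messages, the best known bound for counting the nodes exactly, or summing their inputs, has been $O(n^2/\log n)$ rounds since 2011. This is so even for randomized algorithms against an oblivious adversary. We give the first polynomial improvement in that setting. Our algorithm takes $O(n^{3/2}\log^3 n)$ rounds when nodes broadcast without knowing their neighbors, and $O(n^{4/3}\log^3 n)$ rounds when they know them. It also breaks the quadratic dependence on $n$ in average consensus and strongly convex optimization over time-varying graphs. The algorithm applies the principle of the Push–Pull gradient method to a sparse random set of roots.

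## 1. Introduction

### 1.1 Model

We use the dynamic network model of Kuhn, Lynch and Oshman [2]. A set $V$ of $n$ nodes has distinct $w$-bit identifiers, where $w=O(\log n)$ is known. Nodes have private randomness and start simultaneously. In round $t$, each node broadcasts one message to all its neighbors in an undirected graph $G_t$. Write $\Gamma_t(u)$ for the neighbors of $u$, and put $\Gamma_t[u]=\Gamma_t(u)\cup\{u\}$ and $d_t(u)=|\Gamma_t(u)|$.

There are two variants.

- In the **blind** model, which is that of [2,3], a node chooses its message knowing nothing about $G_t$.
- In the **aware** model, a node learns the identifiers of its current neighbors before choosing its message. There is still only one exchange per round.

The sequence is **$B$-connected** if the union of any $B$ consecutive graphs is connected. The basic case is $B=1$. The sequence has **flooding time at most $D$** if a message flooded from any node, starting in any round, reaches everyone within $D$ rounds. A $B$-connected sequence has flooding time at most $B(n-1)$.

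An **oblivious** adversary knows the algorithm and chooses an arbitrary graph sequence, but does not see the nodes' coins. "With high probability" (w.h.p.) means with probability $1-O(n^{-\alpha})$, for any fixed integer $\alpha\ge1$. The notation $\tilde O$ hides powers of $\log n$.

### 1.2 The problem and the best previous results

Kuhn, Lynch and Oshman count the nodes in $O(n^2)$ rounds with $O(\log n)$-bit messages. Their method in effect floods every identifier, and they ask whether counting is really as hard as all-to-all dissemination [2]. We address the algorithmic question:

> Can exact counting and summation be done in $n^{2-\Omega(1)}$ rounds with $O(\log n)$-bit messages, on every sequence of connected graphs?

**Exact computation.** Haeupler and Karger [3] use network coding to obtain $O(n^2/\log n)$ rounds. They reach linear time with messages of $\sqrt n\log n$ bits. Their algorithms tolerate an adaptive adversary, but to my knowledge no better bound was known against an oblivious one, in either variant. Against a strongly adaptive adversary, all-to-all dissemination by token forwarding requires $\Omega(n^2/\log n)$ rounds [4]. Deterministic counting in anonymous networks with a leader is possible in $O(n^3)$ rounds [5].

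**Approximation.** Sampling estimates a nonnegative sum to relative error $\varepsilon$ in $\tilde O(n/\varepsilon^2)$ rounds [2,6,7]. Exact counting needs $\varepsilon<1/n$, so this does not help.

**Restricted dynamics.** Faster algorithms are known when a spanning subgraph of small diameter persists for several rounds [8,9], or when the graphs are regular and mix rapidly [10]. We do not require any edge to last for two rounds, and we do not restrict degrees or expansion.

**Consensus and optimization.** Averaging to accuracy $\varepsilon$ takes $O(n\log(1/\varepsilon))$ rounds on a fixed graph [12]. On time-varying graphs the corresponding bound is $O(Bn^2\log(1/\varepsilon))$ [11].

For smooth strongly convex optimization with condition number $\kappa$, the best gossip methods take $O(\chi\sqrt\kappa\log(1/\varepsilon))$ rounds [13]. The network condition number $\chi$ is $\Theta(n^2)$ on time-varying paths. Recent improvements assume slow variation [14].

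### 1.3 New results

We answer the question affirmatively for oblivious adversaries.

**Theorem 1.** Let $B=1$, let the adversary be oblivious, and suppose the nodes know only $w$. There is a randomized algorithm with $O(\log n)$-bit messages in which, w.h.p., every node outputs the exact value of $n$ and the exact sum of the nodes' $w$-bit inputs, and stops within

- $O(n^{3/2}\log^3n)$ rounds in the blind model;
- $O(n^{4/3}\log^3n)$ rounds in the aware model.

Given a rough estimate of $n$, the algorithm never errs and works more generally.

**Theorem 2.** Let the sequence be $B$-connected with flooding time at most $D$. Suppose the nodes know $B$, $D$ and a power of two $N$ with $n\le N\le16n$. Without loss of generality, $D\le BN$. Let the inputs $x_u$ lie in any abelian group.

There is an algorithm in which all nodes always output $\sum_u x_u$ and stop simultaneously. Each message holds at most one group element and $O(\log n)$ further bits. Each node keeps $O(1)$ group elements between rounds. Against an oblivious adversary, the number of rounds, in expectation and w.h.p., is

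$$
O\big(B^{1/2}(Dn)^{3/4}\log^3n\big)\ \text{ (blind)},\qquad
O\big((BDn)^{2/3}\log^3n\big)\ \text{ (aware)}.
$$

Throughout, put $\gamma=3$ in the blind model and $\gamma=2$ in the aware model. Put $\beta=2\gamma/(\gamma+1)$, which is $3/2$ or $4/3$ respectively.

**Corollary 3.** Let $B=1$, and suppose the nodes know a common estimate of $n$ within a factor of two.

**(a) Late adversaries.** Suppose the adversary chooses $G_t$ knowing all coins tossed up to round $t-\tau$, where $\tau\ge1$ is known. Then exact summation takes $\tilde O(n^\beta+n^2/\tau^{1/\gamma})$ rounds w.h.p. Thus any polynomial delay gives a subquadratic exponent.

**(b) Longer messages.** With $O(b)$-bit messages, where $\log n\le b\le\sqrt n$, exact counting against an oblivious adversary takes $\tilde O(n+(n/b)^\beta)$ rounds w.h.p. Near-linear time is reached at $b=n^{1/3}$ in the blind model and at $b=n^{1/4}$ in the aware model.

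**(c) Optimization.** Let node $u$ hold a differentiable function $f_u$. Suppose $f=\sum_uf_u$ is $L$-smooth and $\mu$-strongly convex, with $L,\mu$ known, and put $\kappa=L/\mu$. From a common point $z_0$, all nodes can compute a common $z$ with $f(z)-f^*\le\varepsilon(f(z_0)-f^*)$. They use $O(\sqrt\kappa\log(2/\varepsilon))$ gradients each. Against an oblivious adversary, the expected number of rounds is

$$
O\big(n^\beta\log^3n\cdot\sqrt\kappa\,\log(2/\varepsilon)\big).
$$

Messages hold one vector and $O(\log n)$ bits, and nodes keep $O(1)$ vectors.

Part (c) does not contradict the lower bound of [13]. That bound is stated in terms of $\chi$ and is proved on stars, where $\chi=\Theta(n)$.

### 1.4 The idea

The Push–Pull method of Pu, Shi, Xu and Nedić [1] replaces doubly stochastic mixing by two operations. A column-stochastic operation conserves a sum while *pulling* it toward a set of roots. A row-stochastic operation *pushes* information outward from roots. Neither has to mix uniformly, provided they have roots in common.

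In a dynamic network the two operations have very different costs. Pushing is just copying, so one value reaches everyone in $n$ rounds. Pulling must conserve the sum, and it proceeds at the speed of a random walk. With a single root, pulling is slow. With $n$ roots, pushing is slow.

We use $\tilde O(n/s)$ random roots, so pushing costs $\tilde O(n^2/s)$ rounds. A partial sum now needs to *see* only about $s$ distinct nodes to find a root. Our main technical result is that it can do so in $\tilde O(s^\gamma)$ rounds on any sequence of connected graphs. Balancing the two costs gives the exponent $\beta$.

There are two obstacles. A symmetric walk can be slowed by nodes of degree far larger than $s$. Also, a blind node cannot address a neighbor it has never met. Both difficulties involve a node that is meeting many others. We therefore let the walk *park* at such a node and wait for a root to come by. The parking probability is small enough that the adversary cannot lure the walk to nodes that have stopped meeting others.

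Several tools come from earlier work. Short walks to random landmarks appear in time–space tradeoffs for static connectivity [18,19]. Lemma 7 is a Nash-type argument; see [15,16] for time-inhomogeneous chains. Metropolis walks on dynamic graphs are studied in [17]. The bound on degrees along a shortest path is folklore, and Lemma 9 is a coarse form of the sampling in [2,6].

## 2. The algorithm

Let $\ell=\log_2N$, and let $s$ be a power of two with $2\le s\le n$. We use the following parameters.

| | parking rate $\eta$ | bad-round bound $h$ | resistance bound $\rho$ |
|---|---|---|---|
| blind | $1/(8s^2)$ | $2s$ | $12s^2$ |
| aware | $1/(4s)$ | $1$ | $36s$ |

In both cases $\eta hs=1/4$. Put $R=16B\rho$, and let $J$ be the least positive integer with

$$J\ge 2Rs(1+\ln J).\tag{1}$$

The pull stage has $P=700(\alpha+1)\ell^2$ phases, each of

$$T=BJ=O\big(B^2s^\gamma\log(Bs)\big)$$

rounds. Within a phase, rounds are numbered $1,\dots,T$.

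### 2.1 Pull stage

Each node has a **vault**, initially $0$, and holds at most one **packet**. Initially, node $u$ holds a packet of value $x_u$.

At the start of each phase, every node $v$ draws a fresh **level** $\lambda_v\in\{0,\dots,\ell\}$ with $\Pr[\lambda_v\ge j]=2^{-j}$ for $0\le j\le\ell$. It is a **root** of this phase if $\lambda_v\ge\log_2s$.

At the same time, every packet gets a new **header** with three fields:

- a name, equal to the identifier of its current holder;
- a status, initially *mobile*, which may later become *parked*;
- a threshold $\theta$, uniform on $\{\log_2s,\dots,\ell\}$.

In each round, every node broadcasts its identifier, its level, and the control data described in §2.2. A node $u$ holding a packet also broadcasts the packet and an instruction. It tosses a fair coin to choose between two actions.

**Heads: offer.** Let the packet have value $y$. Every $v\in\Gamma_t[u]$ with $\lambda_v\ge\theta$ adds $y$ to its vault. The holder counts the number $m$ of such nodes from the messages it receives, and replaces $y$ by $(1-m)y$. If $m=1$, it deletes the packet. Otherwise the packet stays in place with its header unchanged.

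**Tails: step.** A parked packet does nothing. A mobile packet follows §2.2.

At the end of the round, packets at the same node are merged. Their values are added, and the header with the smallest name is kept.

After the last phase, each remaining packet is added to its holder's vault and deleted.

### 2.2 The step rules

The holder $u$ chooses at most one instruction, with the probabilities listed below. These are conditional on tails. An executed "move to $v$" transfers the packet to $v$ and leaves it mobile. An executed "park at $v$" places it at $v$ and makes it parked. If no instruction is executed, nothing changes.

**Blind model.** Every node $u$ keeps a list $\Lambda_u$, empty at the start of the phase. At the end of round $t$ it adds $\Gamma_t(u)$ to the list. If the list then has at least $s$ members, it empties the list. Thus $|\Lambda_u|<s$ at the start of every round. All conditions below refer to the lists at the start of the round.

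| instruction | probability | executed exactly when |
|---|---|---|
| move to $v$, for each $v\in\Lambda_u$ | $1/(2s)$ | $v\in\Gamma_t(u)$ and $u\in\Lambda_v$ |
| park at $v$, for each $v\in\Lambda_u$ | $2\eta$ | $v\in\Gamma_t(u)$ and $u\notin\Lambda_v$ |
| park at $u$ | $2\eta$ | $\Gamma_t(u)\not\subseteq\Lambda_u$ |

The probabilities sum to at most $1/2+1/(4s)<1$.

Both endpoints must know whether a transfer is executed. The receiver $v$ clearly does. For the sender, we arrange two things. Every node $v$ broadcasts the last round $e_v$ at whose end it emptied its list, with $e_v=0$ if there is none. Every node $u$ stores, for each $v\in\Lambda_u$, the last earlier round $r$ in which they were adjacent. Then $u\in\Lambda_v$ if and only if $r>e_v$, which $u$ can check.

**Aware model.** Every non-isolated node $v$ broadcasts $d_t(v)$ and a fresh uniform $\zeta_v\in\{1,\dots,d_t(v)\}$.

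If $d_t(u)\ge s$, the packet parks at $u$ with probability $2\eta$. If $d_t(u)<s$, the choices are as follows.

| instruction | probability | executed exactly when |
|---|---|---|
| move to $v$, for each $v\in\Gamma_t(u)$ | $1/(2d_t(u))$ | $d_t(v)<s$ and $\zeta_v\le d_t(u)$ |
| park at $v$, for each $v\in\Gamma_t(u)$ | $2\eta$ | $d_t(v)\ge s$ |

The probabilities sum to at most $1$, and both endpoints can evaluate each condition.

### 2.3 Push stage

Repeat the following operation. Every node with a nonzero vault that has not yet been announced proposes the pair (identifier, vault). For $D$ rounds, all nodes forward the proposal with the smallest identifier they have seen. Everyone then knows the same winning proposal. Each node adds its value to the output, and the winner marks its vault as announced.

All nodes stop after the first repetition with no proposal. If $k$ vaults are nonzero, this takes $D(k+1)$ rounds.

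### 2.4 Correctness

The sum of all packet values and vaults always equals $\sum_ux_u$. An offer preserves it because $my+(1-m)y=y$. A transfer preserves it because both endpoints agree on whether the transfer occurred. Merges also preserve it. Hence the output is correct for every outcome of the coins.

This is the conservation law $\mathbf 1^{\mathsf T}C=\mathbf 1^{\mathsf T}$ of Push–Pull, with negative entries permitted when several roots accept one offer.

It remains to show that few vaults are nonzero.

**Proposition 4.** Suppose the graphs of each phase are determined before the coins of that phase are tossed. With probability at least $1-2N^{-\alpha}$, at most $6PN/s$ vaults are nonzero after the pull stage.

## 3. One walker sees many nodes

Fix the graphs $G_1,\dots,G_T$ of a phase. This also fixes all lists $\Lambda_u$, since they depend only on the graphs.

A **walker** starts mobile at an arbitrary node $X_0$. It follows the rules for a packet, but is never merged or deleted. Let $X_t$ be its position after round $t$. Its motion does not depend on levels or thresholds.

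### 3.1 Properties of the step rules

We define *flagged* nodes and *regular* edges of $G_t$.

- In the blind model, $v$ is flagged if $\Gamma_t(v)\not\subseteq\Lambda_v$. An edge $uv$ is regular if $u\in\Lambda_v$ and $v\in\Lambda_u$.
- In the aware model, $v$ is flagged if $d_t(v)\ge s$. An edge is regular if neither endpoint is flagged.

Consider a mobile walker at $u$ just before round $t$. Let $c_t(u,v)$ be the probability that it moves to $v\ne u$ and remains mobile. Let $k_t(u)$ be the probability that it parks. These probabilities include the fair coin. The rules give three properties directly.

**(W1)** The function $c_t$ is symmetric and vanishes off regular edges. On a regular edge,

$$
c_t(u,v)=\frac1{4s}\ \text{ (blind)},\qquad
c_t(u,v)=\frac1{4\max\{d_t(u),d_t(v)\}}\ \text{ (aware)}.
$$

Moreover, $\sum_vc_t(u,v)+k_t(u)\le1/2$.

**(W2)** The walker can park only at flagged nodes of $\Gamma_t[u]$. It parks at each with probability at most $\eta$.

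**(W3)** If $u$ is incident to an irregular edge of $G_t$, then $k_t(u)\ge\eta$.

To check (W3) in the blind model, let $uv$ be irregular. If $v\notin\Lambda_u$, then "park at $u$" is executed whenever it is chosen. Otherwise $u\notin\Lambda_v$, and "park at $v$" is executed whenever it is chosen.

Call $(v,t)$ **good** if

$$\Big|\bigcup_{t<r\le T}\Gamma_r(v)\Big|\ge s.$$

Call it **bad** if $v$ is flagged in round $t$ but $(v,t)$ is not good.

**Lemma 5.** For each node $v$, at most $h$ pairs $(v,t)$ are bad.

*Proof.* In the aware model, every flagged round of $v$ except the last is good.

In the blind model, the rounds that are not good for $v$ form a suffix $t_0,\dots,T$. Let $W$ be the set of neighbors that $v$ has after round $t_0$, so $|W|\le s-1$.

The list is emptied at most once after round $t_0$, because after such an emptying it remains a subset of $W$. Every flagged round after $t_0$ adds to the list a member of $W$ that was absent. There are therefore at most $s-1$ such rounds up to and including the emptying, and at most $s-1$ after it. Including $t_0$ gives at most $2s-1$ bad pairs. ∎

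### 3.2 Escaping from small sets

Divide the phase into $J$ **blocks** of $B$ consecutive rounds.

**Lemma 6.** Let $I$ be a block, let $S\subseteq V$ have $|S|<s$, and let $u_0\in S$. There are a simple path $u_0,\dots,u_q$ with $0\le q<s$, and rounds $t_1,\dots,t_q\in I$, such that

$$
\sum_{i=1}^q\frac1{c_{t_i}(u_{i-1},u_i)}+\frac1\eta\le\rho,\tag{2}
$$

and at least one of the following holds:

1. $u_q\notin S$;
2. $k_{t_*}(u_q)\ge\eta$ for some $t_*\in I$.

The rounds $t_i$ need not be increasing.

*Proof.* Let $H$ be the union of the graphs in $I$. It is connected, and $S\ne V$ because $s\le n$. Take a shortest path $u_0,\dots,u_p$ in $H$ from $u_0$ to $V\setminus S$. Then $p\le|S|<s$. Assign each edge a round of $I$ in which it is present.

If every edge is regular in its assigned round, take $q=p$. Otherwise, stop just before the first irregular edge. In that case (W3) gives alternative 2.

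In the blind model, the left side of (2) is at most $4s^2+8s^2=\rho$.

In the aware model, all $H$-neighbors of $u_0,\dots,u_{p-2}$ lie in $S$, since the path is shortest. For the same reason, any node is adjacent to at most three nodes of the path. Hence

$$\sum_{i\le p-2}\deg_H(u_i)\le3s.$$

Bounding the maximum of two degrees by their sum, the retained edges with index $i\le p-2$ contribute at most $4\cdot2\cdot3s=24s$. At most two other edges are retained. They are regular, so each contributes at most $4s$. Finally, $1/\eta=4s$. The total is at most $36s$. ∎

### 3.3 Return probabilities

Let $Q_t$ be the matrix with off-diagonal entries $c_t(u,v)$ and diagonal entries $1-\sum_vc_t(u,v)-k_t(u)$. It is the transition matrix of the walker, with parking treated as killing. By (W1), it is symmetric and nonnegative, with row and column sums at most $1$.

**Lemma 7.** Let $M$ be the product, in time order, of the matrices $Q_t$ over $i\ge1$ consecutive blocks. Then for all $u,v$,

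$$M(u,v)\le\frac2s+\frac{2R}{i}.$$

*Proof.* Norms without subscripts are Euclidean.

**One round.** Put $A_t=I-Q_t$ and

$$
\mathcal E_t(f)=\langle f,A_tf\rangle
=\sum_{\{u,v\}}c_t(u,v)\big(f(u)-f(v)\big)^2+\sum_uk_t(u)f(u)^2.
$$

By (W1) and Gershgorin's theorem, the eigenvalues of $A_t$ lie in $[0,1]$. Since $2x-x^2\ge x\ge x^2$ on this interval,

$$
\|f\|^2-\|Q_tf\|^2\ \ge\ \mathcal E_t(f)\ \ge\ \|f-Q_tf\|^2.\tag{3}
$$

**One block.** Let $f_0\ge0$ satisfy $\|f_0\|_1\le1$ and $a:=\|f_0\|^2\ge2/s$. Apply the $B$ matrices of one block in any order, obtaining $f_1,\dots,f_B$. Put $\Delta=\|f_0\|^2-\|f_B\|^2$. We claim that

$$\Delta\ge a^2/R.\tag{4}$$

Write $f^{(t)}$ for the vector to which $Q_t$ is applied, and put

$$g(u)=\sum_{j=1}^B|f_j(u)-f_{j-1}(u)|.$$

By (3) and Cauchy–Schwarz,

$$
\sum_t\mathcal E_t(f^{(t)})\le\Delta,\qquad \sum_ug(u)^2\le B\Delta.\tag{5}
$$

Let $u_0$ maximize $f_0$. Then $f_0(u_0)\ge a$, because $\|f_0\|_1\le1$. The set $S=\{u:f_0(u)>a/2\}$ contains $u_0$ and has size less than $2/a\le s$. Take the path given by Lemma 6.

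Telescope along this path, crossing its $j$th edge using the vector $f^{(t_j)}$. Switching between two of the vectors at a node $u$ changes the value by at most $g(u)$. In alternative 1 the path ends at the value $f_0(u_q)\le a/2$. In alternative 2 it ends at $f^{(t_*)}(u_q)$. In either case,

$$
\frac a2\le
\sum_{j=1}^q\big|f^{(t_j)}(u_{j-1})-f^{(t_j)}(u_j)\big|+\omega+\sum_{j=0}^qg(u_j),
$$

where $\omega=0$ in alternative 1 and $\omega=f^{(t_*)}(u_q)$ in alternative 2.

The edge differences and $\omega$ correspond to distinct terms of $\sum_t\mathcal E_t(f^{(t)})$. By Cauchy–Schwarz, (2) and (5), their total is at most $\sqrt{\rho\Delta}$. The last sum has at most $s\le\rho$ terms, so it is at most $\sqrt{\rho B\Delta}$. Hence $a/2\le2\sqrt{\rho B\Delta}$, which is (4).

**Many blocks.** Start from a standard basis vector and apply consecutive blocks, either forward or backward in time. The vector stays nonnegative with $\ell_1$ norm at most $1$. Let $a_j$ be its squared norm after $j$ blocks. The sequence is nonincreasing, and $a_0=1$.

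If $a_{j+1}\ge2/s$, then (4) gives $1/a_{j+1}\ge1/a_j+1/R$. Therefore

$$a_j\le\max\Big\{\frac2s,\frac R{R+j}\Big\}.\tag{6}$$

Write $M=M_1M_2$, where the factors span $\lfloor i/2\rfloor$ and $\lceil i/2\rceil$ blocks. Since every $Q_t$ is symmetric, (6) applies to both $M_1^{\mathsf T}\mathbf e_u$ and $M_2\mathbf e_v$. Thus

$$
M(u,v)\le\|M_1^{\mathsf T}\mathbf e_u\|\,\|M_2\mathbf e_v\|
\le\max\Big\{\frac2s,\frac R{R+\lfloor i/2\rfloor}\Big\}
\le\frac2s+\frac{2R}i.\qquad∎
$$

### 3.4 The exploration lemma

Let $\xi_t=1$ if the walker's fair coin shows heads in round $t$, and $\xi_t=0$ otherwise. Define the nodes it has *seen* by round $t$, and the nodes to which it makes an *offer*:

$$
Z_t=\bigcup_{1\le r\le t}\Gamma_r[X_{r-1}],\qquad
U=\bigcup_{t:\,\xi_t=1}\Gamma_t[X_{t-1}].
$$

The set $Z_t$ is determined before the coins of round $t$ are tossed.

**Lemma 8.** $\mathbb E\min\{|U|,s\}\ge s/128$.

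*Proof.* We first show that

$$\Pr\big[|Z_T|\ge s/32\big]\ge1/2.\tag{7}$$

**Walkers that park.** Suppose the walker parks at $v$ in round $t$, and $|Z_T|<s$. It stays at $v$ for the rest of the phase, so $(v,t)$ is not good. By (W2), the pair is bad and $v\in Z_t$. Also $|Z_t|<s$. Applying the probability bound in (W2) to each round gives

$$
\Pr\big[\text{parks and }|Z_T|<s\big]
\le\eta\,\mathbb E\sum_{t=1}^T\mathbf 1_{\{|Z_t|<s\}}\,\#\{v\in Z_t:(v,t)\text{ is bad}\}.
$$

The sets $Z_t$ are nested. On every trajectory, fewer than $s$ distinct nodes therefore contribute to the sum. By Lemma 5, each contributes at most $h$ times. The probability is at most $\eta hs=1/4$.

**Walkers that never park.** Let $Y$ count the ordered pairs $(i,j)\in\{0,\dots,J-1\}^2$ such that $X_{iB}=X_{jB}$ and the walker is mobile at both times. By the Markov property, Lemma 7 and (1),

$$
\mathbb EY\le J+2J\sum_{i=1}^J\Big(\frac2s+\frac{2R}i\Big)
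\le\frac{4J^2}s+5JR(1+\ln J)\le\frac{8J^2}s.
$$

If the walker never parks, then by Cauchy–Schwarz its $J$ sampled positions include at least $J^2/Y$ distinct nodes. All of them lie in $Z_T$. Markov's inequality gives

$$
\Pr\big[\text{never parks and }|Z_T|<s/32\big]\le\Pr\big[Y>32J^2/s\big]\le\frac14.
$$

The two cases together prove (7).

**From seeing to offering.** Put $\delta_t=\min\{|Z_t|,s\}-\min\{|Z_{t-1}|,s\}$, where $Z_0=\emptyset$. The sets $Z_t\setminus Z_{t-1}$ are disjoint and have size at least $\delta_t$. Each lies in $U$ when $\xi_t=1$. Since $\sum_t\delta_t\le s$,

$$\min\{|U|,s\}\ge\sum_t\xi_t\delta_t.$$

The coin $\xi_t$ is independent of $\delta_t$. So the right side has expectation $\frac12\mathbb E\min\{|Z_T|,s\}$, which is at least $s/128$ by (7). ∎

## 4. Proofs of the main theorems

### Proof of Proposition 4

Condition on the history before a phase and on the graphs of that phase.

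Associate a walker with each packet present at the start of the phase. Whichever packet carries a given header uses the coins of that header's walker. In the aware model, all walkers share the values $\zeta_v$. This reproduces the algorithm's distribution, because distinct packets have distinct names. By induction, as long as a header survives, its packet has the same position and status as its walker.

Fix one header, with threshold $\theta$ and walker's offer set $U$. Suppose exactly one node of $U$ has level at least $\theta$. If the header survives until the walker's first offer to that node, then $m=1$ in that round and the packet is deleted. So in this event the header does not survive the phase.

The set $U$, the threshold and the levels are independent. Condition on $U$, with $z=|U|\ge1$, and put

$$j=\max\{\log_2s,\lceil\log_2z\rceil\}\le\ell.$$

We have $\theta=j$ with probability at least $1/\ell$. Since $z\le2^j$, the probability that exactly one node of $U$ has level at least $j$ is

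$$
z2^{-j}(1-2^{-j})^{z-1}\ge\frac{z2^{-j}}e\ge\frac{\min\{z,s\}}{2es}.
$$

By Lemma 8, the header disappears with probability at least $1/(256e\ell)\ge1/(700\ell)$.

No packet is ever created, and each packet carries one header. By linearity of expectation, every phase multiplies the expected number of packets by at most $1-1/(700\ell)$. This needs no independence between walkers. The probability that any packet survives all $P$ phases is at most

$$ne^{-P/(700\ell)}\le Ne^{-(\alpha+1)\ell}\le N^{-\alpha}.$$

If no packet survives, only nodes that were roots in some phase have nonzero vaults. The number of (node, phase) pairs in which the node is a root is binomial with mean at most $PN/s$. By the Chernoff bound, it exceeds $6PN/s$ with probability at most $2^{-6PN/s}\le N^{-\alpha}$. ∎

### Proof of Theorem 2

Both claimed running times have the form

$$O\big(B^{2/(\gamma+1)}(DN)^{\gamma/(\gamma+1)}\ell^3\big).\tag{8}$$

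If $N<4096$ or $DN<16B^2$, put each input in its node's vault and run only the push stage. This takes $O(DN)$ rounds. In both cases $DN=O(B^2)$, using $D\le BN$ in the first, so the time is within (8).

Otherwise, let $s$ be the largest power of two not exceeding $(DN/B^2)^{1/(\gamma+1)}$. Then

$$2\le s\le N^{2/3}\le N/16\le n.$$

Also $B\le N^2$, so $\log T=O(\ell)$ and all control data fit in $O(\log n)$ bits. Between rounds a node keeps a vault, a packet, a forwarded proposal and its running output.

Correctness was shown in §2.4. By Proposition 4, with probability at least $1-2N^{-\alpha}$ the running time is at most

$$
PT+D(6PN/s+1)=O\big(\ell^3B^2s^\gamma+\ell^2DN/s\big),\tag{9}
$$

which is within (8). The push stage never takes more than $D(n+1)$ rounds. The exceptional event therefore adds only $O(D)$ to the expectation. ∎

### Removing the estimate of $n$

**Lemma 9.** Let $B=1$ and let the adversary be oblivious. Knowing only $w$, the nodes can w.h.p. stop simultaneously, within $O(nw)$ rounds, with a common power of two $N\in[n,16n)$.

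*Proof.* Run stages $M=1,2,4,\dots$, each with $K=8(\alpha+3)w$ independent trials. In a trial, every node raises a signal with probability $1/M$, and the OR of the signals is flooded for $M$ rounds. A node stops at the end of a stage, with $N=M$, if it saw a signal in at most $3K/8$ of the trials.

We analyze the run in which nobody stops. It agrees with the actual run up to the first stop.

Suppose $M<n$. Trace backward in time the set of nodes that can reach a given node by the end of a trial. It grows in each round until it equals $V$, so it has at least $M$ members. It is fixed by the graph sequence. The node thus sees a signal with probability at least $1-1/e>5/8$. By Hoeffding's inequality, it stops in this stage with probability at most $e^{-K/8}$. There are at most $w$ such stages.

If $M\ge n$, every flood completes and all nodes make the same decision. In the stage with $8n\le M<16n$, a trial contains a signal with probability at most $1/8$. The stopping test then fails with probability at most $e^{-K/8}$.

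The total failure probability is at most $(nw+1)e^{-K/8}\le n^{-\alpha}$. The stages with $M<16n$ take $O(nK)$ rounds. ∎

### Proof of Theorem 1

Run Lemma 9. Then apply Theorem 2 with $B=1$ and $D=N$ to the inputs $(1,x_u)$ in the group $\mathbb Z_{2N}\times\mathbb Z_{N2^w}$. Group elements have $O(\log n)$ bits. Each true total is smaller than its modulus, so the result determines both $n$ and $\sum_ux_u$. ∎

## 5. Proof of Corollary 3

The common estimate supplies a valid $N$, and we take $D=N$. We may assume that $n$ exceeds a fixed constant.

**(a)** Choose the largest power of two $s\ge2$ such that $s\le N^{2/(\gamma+1)}$ and $T\le\tau$. If there is none, then $\tau=O(1)$ and the push stage alone meets the bound. Otherwise,

$$s=\tilde\Omega\big(\min\{n^{2/(\gamma+1)},\tau^{1/\gamma}\}\big).$$

Since $T\le\tau$, all graphs of a phase are determined by coins tossed before that phase. Proposition 4 applies, and (9) gives the claim.

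**(b)** We use the following result of Haeupler and Karger [3, Theorem 2.3]. In the blind model with $B=1$ and $n$ known up to a factor of two, $k\le n$ tokens of $d$ bits can be delivered to all nodes w.h.p. in

$$O\big(nkd\log n/b^2+n\log n\big)$$

rounds, using $O(b)$-bit messages with $b\ge\max\{d,\log n\}$.

Run our pull stage with all inputs equal to $1\in\mathbb Z_{2N}$. Replace the push stage by their algorithm, with the pairs (identifier, nonzero vault) as tokens. Here $d=O(\log n)$, and $k=\tilde O(n/s)$ w.h.p. by Proposition 4. The total time is

$$\tilde O\big(s^\gamma+n^2/(sb^2)+n\big).$$

Take $s=\Theta\big((n/b)^{2/(\gamma+1)}\big)$.

**(c)** Every node runs the same copy of Nesterov's accelerated method. This method uses one gradient of $f$ per iteration and satisfies [20, §2.2]

$$
f(z_k)-f^*\le(1-\kappa^{-1/2})^k\Big(f(z_0)-f^*+\frac\mu2\|z_0-z^*\|^2\Big).
$$

By strong convexity, the last factor is at most $2(f(z_0)-f^*)$. Compute each gradient $\nabla f=\sum_u\nabla f_u$ by Theorem 2, in the additive group of real vectors. Every sum is exact, so the nodes' iterates stay identical. Multiplying the number of iterations by the expected time per sum gives the claim. ∎

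Part (c) assumes exact arithmetic, as is usual for such bounds. The factors $1-m$ can make intermediate values large. For fixed-point gradients, modular arithmetic as in Theorem 1 computes the sum exactly and avoids this growth.

## 6. What remains open

Exact counting and summation admit a subquadratic exponent against oblivious adversaries. Given a constant-factor estimate of $n$, the same holds against adversaries with any polynomial delay.

We do not improve the bounds for deterministic algorithms or fully adaptive adversaries, because our proof needs the roots to stay hidden for one phase. We also do not claim that $3/2$ and $4/3$ are optimal. The only general lower bound I know is the trivial $\Omega(n)$.
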